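\documentclass[12pt]{amsart}
\usepackage[a4paper,scale=.78,centering]{geometry}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{openproblem}{Open Problem}

\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hp}{\mathbb{H}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sle}{\mathrm{SLE}_4}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\crad}{crad}
\DeclareMathOperator{\Ent}{Ent}

\title{An invariance principle for the length of the harmonic explorer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The harmonic explorer is a random lattice path which, by a theorem of Schramm and Sheffield, converges to $\sle$ after a change of time. We prove that it converges in the natural parametrization: its number of steps, divided by a deterministic regularly varying function of index $3/2$, converges jointly with the path to the Minkowski content of $\sle$. As for local times of regenerative processes, the count is recovered from the limiting path without any sharp local estimate. The role of regeneration is played by a coupling theorem: two explorers whose domains have the same limit can be made to agree step by step away from the boundary.
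\end{abstract}
\maketitle

\section{Introduction}

The obvious clock for a random lattice path is the number of steps it has taken. Critical planar paths have fractal scaling limits, and the classical theorems on convergence to the Schramm--Loewner evolution (SLE) discard this clock in favour of capacity. A continuous substitute, the natural parametrization, was constructed in \cite{LS} and identified with Minkowski content in \cite{LR}. The rescaled number of steps is expected to converge to it in every model that converges to SLE (see the introduction of \cite{LV}). This was proved for loop-erased random walk in \cite{LV} and for the percolation interface in \cite{HLS}, which builds on \cite{GPS}. The uniform spanning tree is treated in \cite{HS}, and random-cluster interfaces in the recent preprint \cite{OAI}. In all these models the path is part of a random field with a spatial Markov property, and for loop-erased walk there is also an exact formula for the probability of using an edge. Neither is known for the harmonic explorer, which was introduced and shown to converge to $\sle$ in \cite{SS}. To our knowledge, no limit theorem for its length was available. We prove one here.

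Our strategy comes from the invariance principle for local times of Mijatovi\'c and Uribe Bravo \cite{MUB}. They count the visits of a discrete regenerative process to a point, and prove that the count converges when the process and the endpoints of its excursions do. No local limit theorem enters. The normalization is a ratio of a discrete and a continuous quantity and is never computed. Regeneration then shows that the count is asymptotically proportional to the number of small macroscopic excursions, which form a nested array in the sense of \cite{GP} and can be read from the limit. We shall replace excursions by approaches to small macroscopic discs. (A comparison of this kind was made for percolation in \cite{GPS}.)

An example shows that something like regeneration is needed. Toss one coin and, if it shows heads, add a bounded detour to every step of a lattice path. The scaling limit is unchanged, but the length acquires a random factor which the limit does not see. So we must prove that the harmonic explorer keeps no microscopic memory. This is not evident, since each of its steps depends on its entire past, and a change in the past near the tip is felt at every scale.

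\subsection{Statement of the main result}

Consider the triangular lattice with unit edges, one family of which is vertical, and with a vertex at $0$. A \emph{state} $S=(D,a,b)$ consists of a Jordan domain $D$ made of lattice triangles and two distinct boundary edges, the \emph{tip} $a$ and the target $b$. Boundary vertices are black on the arc to the left of $a$ and white on the other arc. Let $h_S$ be the discrete harmonic function equal to $1$ at black vertices and $0$ at white ones, extended linearly to triangles.

The triangle of $D$ adjacent to $a$ is called \emph{active}, and so is its third vertex $v$. If $v$ is uncoloured, we colour it black with probability $h_S(v)$ and white otherwise. The \emph{harmonic explorer} then crosses the active triangle to its other bichromatic edge, and stops if this edge is $b$. If not, this edge is the new tip; we remove the triangle, keep the component adjacent to $b$, and obtain a new state. Let $N$ be the counting measure on the centres of the crossed triangles.

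A \emph{continuum state} $\fD=(D,a,b)$ is a simply connected domain $D\neq\mathbb C$ with two distinct prime ends. We say that $S_n=(D_n,a_n,b_n)$ \emph{converges to $\fD$ at scale} $r_n\to\infty$ if there are conformal maps $f_n:\Hp\to D_n/r_n$ and $f:\Hp\to D$, sending $0$ and $\infty$ to the marked points, such that $f_n\to f$ locally uniformly. (Edges are identified with their midpoints.) Let $\gamma_n$ be the explorer from $S_n$, scaled by $1/r_n$, and let $\gamma$ be chordal $\sle$ in $\fD$. The main theorem of \cite{SS} says that
\begin{equation}\label{eq:SS}
f_n^{-1}(\gamma_n)\to f^{-1}(\gamma)
\end{equation}
in law, uniformly for the spherical metric, when the curves are parametrized by capacity.

Let $\Theta$ be the $3/2$-dimensional Minkowski content measure of $\gamma$. Fix states $S^r$ which converge at scale $r$, as $r\to\infty$, to the unit disc with marked points $-1$ and $1$. With $\Theta$ taken in this disc, define
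\begin{equation}\label{eq:m}
m(r)=\E_{S^r}N(B(0,r/2))\,\big/\,\E\,\Theta(B(0,1/2)).
\end{equation}

\begin{theorem}\label{thm:main}
The function $m$ is regularly varying of index $3/2$. Let $S_n\to\fD$ at scale $r_n$, and consider any coupling in which \eqref{eq:SS} holds in probability. Let $N_n$ be the counting measure of the explorer from $S_n$. Then, for every $\phi\in C_c(D)$,
\[
\frac1{m(r_n)}\int\phi(y/r_n)\,N_n(dy)\to\int\phi\,d\Theta\qquad\text{in }L^1 .
\]
\end{theorem}

Such couplings exist by Skorohod's theorem. No regularity of $D$ is assumed, and the same function $m$ serves for all domains.

\subsection{An application and the coupling theorem}

For regular domains, Theorem \ref{thm:main} gives the conjectured convergence of the parametrized curve.

\begin{theorem}\label{thm:natural}
Let $D$ be bounded by a piecewise smooth Jordan curve. Assume that $\partial D_n/n$ is within uniform distance $O(1/n)$ of $\partial D$, up to parametrization, and that $a_n/n\to a$ and $b_n/n\to b\neq a$. Scale the explorer from $(D_n,a_n,b_n)$ by $1/n$ and let each step take time $1/m(n)$. This curve and its duration converge jointly in law, the curve uniformly, to $\sle$ in $(D,a,b)$ parametrized by Minkowski content and to $\Theta(D)$. The expected number of steps is asymptotic to $m(n)\,\E\,\Theta(D)$, and in particular equals $n^{3/2+o(1)}$.
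\end{theorem}

Here curves are held constant after their duration. Our substitute for the regenerative property is the following result, whose proof is the main new part of the paper.

\begin{theorem}\label{thm:forget}
Let $S_n\to\fD$ and $S_n'\to\fD$ at the same scale $r_n$, and let $K_*\subset D$ be compact. Then the total variation distance between the laws of $N|_{r_nK_*}$ under $\p_{S_n}$ and $\p_{S'_n}$ tends to $0$.
\end{theorem}

The idea is as follows. Two copies of $\sle$ can be merged, so two explorers can be brought macroscopically together. Once there, they may try to merge exactly at a much smaller scale. A success persists with probability bounded below, while a failure is macroscopically invisible, so they may try again any number of times. Hence the probability of merging cannot decay with the scale.

\subsection{Organization of the paper}

Section \ref{sec:prelim} collects known facts and proves three hitting estimates. Theorem \ref{thm:forget} is proved in Section \ref{sec:forget}, and Theorems \ref{thm:main} and \ref{thm:natural} in Section \ref{sec:proof}. Section \ref{sec:conclusion} lists some remaining problems.

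\section{Hitting estimates for the harmonic explorer}\label{sec:prelim}

Put $d_S(y)=\dist(y,\partial D)$ and $Y_S=\min(h_S,1-h_S)$, and let $\crad_S(y)$ be the conformal radius of $D$ at $y$. A subscript $t$ refers to the state after $t$ steps. We keep $h_t$ defined on the initial domain, as the harmonic extension of the colours; it is identically $0$ or $1$ on each discarded component. Then $h_t(y)$ is a martingale and $Y_t(y)$ a supermartingale. An uncoloured active vertex has a black and a white neighbour, so each colour has probability at least $1/6$.

Constants $c,C$ may change from line to line. We use freely the Harnack inequality and the weak Beurling estimate: a random walk crosses an annulus of radii $1\le s<R$ without hitting a given connected set that also crosses it with probability at most $C(s/R)^\beta$. We take $\beta\in(0,1]$ small enough for (E2) below as well. Write $\Hp_t=\Hp\cap B(0,t)$ and $\theta(y)=\arg f^{-1}(y)$. The following facts about the explorer are known.

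\begin{description}
\item[(E1) Convergence] Besides \eqref{eq:SS}, $h_S(y)-\theta(y)/\pi\to0$ uniformly as $d_S(y)\to\infty$ \cite{SS}. By Koebe's theorem, a sequence of states has a convergent subsequence if, for some points $y_n=O(r_n)$ of $D_n$, both $d_{S_n}(y_n)/r_n$ and $Y_{S_n}(y_n)$ are bounded away from $0$ and $\infty$.
\item[(E2) Unforced crossings] Take an annulus of radii $1\le s<R$ whose inner circle meets $\partial D$, and consider the components of its intersection with $D$ that do not separate $a$ from $b$. The probability that the explorer crosses the annulus within one of them is at most $C(s/R)^\beta$; see \cite[\S6]{SS} and \cite[\S4]{KS}.
\item[(E3) Interior tips] Let $S_n\to\fD$, and advance $S_n$ along paths whose images under $f_n^{-1}$ converge uniformly to a non-trivial simple arc in $\Hp\cup\{0\}$. The new states converge to the slit state, and their conformal maps converge uniformly near $0$ \cite[Cor.~2.4]{Pom}. We then speak of convergence \emph{with an interior tip}. In that case \eqref{eq:SS} gives Euclidean convergence of the paths up to any finite capacity.
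\end{description}

We also need the following properties of $\sle$.

\begin{description}
\item[(S1) Paths] It is simple, transient and does not touch the boundary \cite{RS}, and it is reversible \cite{Zhan}. With positive probability it stays uniformly close to any given simple arc in $\Hp\cup\{0\}$ from $0$ \cite[Lemma 2.3]{MW}. With positive probability it avoids any closed set which is away from the marked points and does not separate them.
\item[(S2) Local equivalence] If two continuum states agree near the tip, the laws of the curves are equivalent until they approach a target or the set where the domains differ. The density tends to $1$ as the stopping time decreases to $0$ (see \cite{LSW,Law}).
\item[(S3) Content] Put $G(y)=\crad(y)^{-1/2}\sin\theta(y)$. By \cite{LR}, the curve hits $B(y,\eps)$ with probability at most $C\eps^{1/2}G(y)$ if $2\eps\le d(y)$, and $\E\,\Theta(dy)$ is a universal multiple of $G(y)\,dy$. The restriction of $\Theta$ to an arc of $\gamma$ is determined by that arc, and $t\mapsto\Theta(\gamma[0,t])$ is continuous and strictly increasing.
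\item[(S4) Two-sided radial SLE] In the time $-\log\crad(y)$, the angle $\theta(y)$ is a Brownian motion killed on leaving $(0,\pi)$, and $G(y)$ is a martingale. Weighting by it gives radial $\sle(2)$ towards $y$ \cite{LR}. The driving pair of this process, shifted in time, converges in law to a unique stationary process \cite[Prop.~2.1]{MS}.
\end{description}

When curves are stopped on hitting a line or a circle, we tacitly move it slightly, if necessary, so that the hitting time is almost surely continuous at the limiting curve.

\begin{lemma}\label{lem:hit}
There is $d_0$ such that the following hold for every $\eps>0$, with constants depending on $\eps$ in (ii) and (iii). Let $d=d_S(y)\ge d_0$.
\begin{enumerate}
\item[(i)] The explorer crosses a triangle meeting $\bar B(y,d/2)$ with probability at most $CY_S(y)$.
\item[(ii)] For $1\le s\le d$, it crosses a triangle meeting $\bar B(y,s)$ with probability at most $C(s/d)^{1/2-\eps}$.
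\item[(iii)] If $Y_S(y)\ge1/4$, it comes within distance $C$ of $y$ with probability at least $c\,d^{-1/2-\eps}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $x$ be a vertex nearest to $y$, so that $Y_S(x)\le CY_S(y)$. Let $g_t$ be the Green function of the walk killed at coloured vertices. If the active vertex $v$ is uncoloured, let $q_t$ be the probability that this walk, started at $x$, hits $v$. The increment of $h_t(x)$ has conditional variance at least $5q_t^2/36$, while
\[
g_t(x,x)-g_{t+1}(x,x)=q_t^2\,g_t(v,v)\le3q_t^2 .
\]
Since $h_\infty(x)$ has variance at most $Y_S(x)$, we get $\E[g_0(x,x)-g_\infty(x,x)]\le CY_S(x)$. On the event in (i), the new coloured vertices cross the annulus of radii $3d/5$ and $4d/5$ about $x$. The walk then hits them before leaving $B(x,4d/5)$ with probability at least $c$, and $g_0(\cdot,x)\ge c$ there. So $g_0(x,x)-g_\infty(x,x)\ge c$, and Markov's inequality applies.

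(ii) Fix a large $\lambda$. For all large $d$, the probability of coming within $d/\lambda$ of $y$ is at most $C\lambda^{-1/2}$, with $C$ independent of $\lambda$. Indeed, along a sequence of counterexamples we may assume either that $Y(y)\to0$, and use (i), or that the states converge, and use (E1) and (S3). Choose $\lambda$ with $C\le\lambda^\eps$ and iterate with the Markov property.

(iii) By (E1), (S4) and the same compactness argument, if $\crad(y)$ is large and $Y(y)\ge1/4$, then with probability at least $c\lambda^{-1/2}$ the explorer reaches a state with $Y(y)\ge1/4$ in which $\crad(y)$ has been divided by a factor in $[\lambda,2\lambda]$. Choose $\lambda$ with $c\ge\lambda^{-\eps}$ and iterate.
\end{proof}

\section{Asymptotic regeneration of the harmonic explorer}\label{sec:forget}

This section proves Theorem \ref{thm:forget}. Let $X$ be a functional of the path, possibly undefined on some event. The \emph{overlap} of two states is
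\[
O(S,S')=\sum_x\min\bigl(\p_S(X=x),\p_{S'}(X=x)\bigr).
\]
Suppose that the two explorers are run up to stopping times, under any coupling, reaching states $\tilde S$ and $\tilde S'$. If these initial pieces have no effect on $X$, concavity of the minimum gives
\begin{equation}\label{eq:concave}
O(S,S')\ge\E\,O(\tilde S,\tilde S').
\end{equation}
This inequality can be applied several times in succession.

\subsection{The cost of keeping two explorers together}

\begin{lemma}\label{lem:entropy}
Suppose that two explorers have arrived at the same tip and active triangle. Let $K\subset\Omega$ be finite sets of vertices, interior to both initial domains, such that the two colourings agree on $\Omega$. Let $P,P'$ be the laws of the two continuations, stopped when the active triangle has a vertex outside $K$. Let $\chi\ge0$ vanish on $K$, and assume that $|h_t-h'_t|\le\chi$ on the outer vertex boundary $\partial\Omega$ after every common continuation within $K$. Then the relative entropy satisfies
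\[
\Ent(P|P')\le C\mathscr E(\chi),\qquad \mathscr E(\chi)=\sum_{xy}(\chi(x)-\chi(y))^2,
\]
where the sum is over edges with an endpoint in $\Omega$.
\end{lemma}

\begin{proof}
Count time from the present. Let $C_t\subset K$ be the set of endpoints of the tips at times $0,\dots,t$. Let $\chi_t$ be harmonic in $\Omega\setminus C_t$, zero on $C_t$ and equal to $\chi$ on $\partial\Omega$. The difference $h_t-h_t'$ vanishes at the coloured vertices of $\Omega$ and is harmonic at the others, so $|h_t-h'_t|\le\chi_t$ on $\Omega$. A step with uncoloured active vertex $v$ therefore contributes at most $C\chi_t(v)^2$ to the entropy, and the other steps contribute nothing.

The function $\chi_t-\chi_{t+1}$ vanishes on $C_t\cup\partial\Omega$, which contains a neighbour of $v$, and equals $\chi_t(v)$ at $v$. By orthogonality,
\[
\mathscr E(\chi_{t+1})-\mathscr E(\chi_t)=\mathscr E(\chi_t-\chi_{t+1})\ge\chi_t(v)^2 .
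\]
Sum over $t$, and note that $\mathscr E(\chi_t)\le\mathscr E(\chi)$ by Dirichlet's principle.
\end{proof}

Small entropy gives small total variation distance by Pinsker's inequality. Bounded entropy is also useful. If $\Ent(P|P')\le\eta$, then $(\log dP/dP')^+$ has $P$-mean at most $\eta+1$, so that
\begin{equation}\label{eq:overlap}
P(E)\ge q\quad\Longrightarrow\quad\sum_{x\in E}\min(P(x),P'(x))\ge\frac q2\,e^{-2(\eta+1)/q}.
\end{equation}

\subsection{Merging at a single scale}

Fix $L\ge100$ so large that the bound in (E2) is at most $1/4$ when $s/R=60/L$. Let $H=\{y:\re y>0,\ |y|<L\}$. We first show that, arbitrarily near the tip, $\sle$ has a fixed chance of entering a standard position.

\begin{lemma}\label{lem:approach}
There is $c_1>0$ with the following property. For every $\fD$ and $\rho>0$ there are $z$ and $r$, with $B(z,2Lr)\subset f(\Hp_{2\rho})$, such that the following event has probability at least $8c_1$.
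\begin{enumerate}
\item[(i)] The curve $\gamma$ hits $\bar B(z,r/2)$ before leaving $f(\Hp_{2\rho})$. Its arc up to this time avoids $z+r\bar H$, and the union of this arc with $\bar B(z,2Lr/3)$ does not separate $z+3Lr/4$ from $b$.
\item[(ii)] It then enters $\{\re(\cdot-z)>r\}$ before leaving $B(z,2r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By scaling take $\rho=1$. Put $z=f(i)$ and $r=\kappa|f'(i)|$ for a small absolute constant $\kappa$. By Koebe's theorem, $f^{-1}(z+ry)$ is within $\kappa/100$ of $i+\kappa e^{i\vartheta}y$ for $|y|\le2L$ and some angle $\vartheta$. Take a smooth simple arc in $\Hp_2$ from $0$ which meets $B(i,3L\kappa)$ only in a final straight segment, of direction $e^{i\vartheta}$, passing through $i$ and ending at $i+\frac32\kappa e^{i\vartheta}$. The event occurs if $f^{-1}(\gamma)$ follows this arc closely enough. Finitely many arcs suffice for all $\vartheta$, so (S1) gives the result.
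\end{proof}

For lattice paths, ``staying in'' a set refers to the active triangle and ``reaching'' a set refers to the active vertex. Call a state \emph{$r$-ready} if $rH\subset D$ and if, with probability at least $c_1$, the explorer reaches $\{\re\ge r\}$ while staying in $B(0,2r)$. Call a run \emph{proper} if it stays in $B(0,10r)$ until it reaches $\{\re\ge8r\}$, and then stays in $rQ$ until it reaches $\{\re\ge Lr/2\}$, where
\[
Q=\{7<\re y<3L/5,\ |\im y|<1\}.
\]
For a proper run, let $X_r$ be the lattice path between these two times; otherwise $X_r$ is undefined. Let $p(r)$ be the infimum of the overlap for $X_r$ over all pairs of $r$-ready states.

There is $r_0$ such that
\begin{equation}\label{eq:crude}
p(r)\ge c_1 6^{-Cr}\qquad\text{for }r\ge r_0 .
\end{equation}
Indeed, suppose that the explorer has just reached $\{\re\ge r\}$ within $B(0,2r)$. Its tip is a vertical edge, black above and white below, and no vertex of $rH$ to its right is coloured. Draw a polygonal line from the tip to $6r+i/4$, and then horizontally. Colour vertices black above it and white below it. The explorer follows the resulting interface with probability at least $6^{-Cr}$. This run is proper, and its value of $X_r$ does not depend on the state.

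Our aim is to improve \eqref{eq:crude} to a bound independent of $r$.

\subsection{Repeated attempts}

We treat two situations together. In both, $S_n\to\fD$ and $S_n'\to\fD'$ at scale $r_n$.
\begin{description}
\item[Case (a)] $\fD=\fD'$, the functional $X$ is $N|_{r_nK_*}$ for a compact $K_*\subset D$, and $p_n=\inf_{r\ge r_0}p(r)$.
\item[Case (b)] Both sequences converge with an interior tip, at the same point of $\{\re y=6,\ |\im y|<3\}$. Inside $U=H\cap\{\re>5\}$, the two domains are the complement of the same part of an oriented simple curve lying in $\{\re\le6\}$. The functional is $X=X_{r_n}$, and $p_n=\inf_{r_0\le r\le r_n}p(r)$.
\end{description}

\begin{lemma}\label{lem:amplify}
There are $c,w>0$ such that, for every integer $J$ and all large $n$,
\[
O(S_n,S'_n)\ge w\bigl(1-(1-cp_n)^J\bigr).
\]
In case (a), $w$ can be any number smaller than $1$.
\end{lemma}

In case (b) we must allow $p_n\to0$. Therefore every estimate made after a successful merging has to hold for all successful outcomes, and not only for typical ones.

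\begin{proof}
We measure distances in units of $r_n$. For lattice paths, $f(\Hp_t)$ is read as $f_n(\Hp_t)$; on compact subsets of $D$ this makes no difference in the limit. Let $\mathscr P_n(\delta)$ be the set of pairs that can be reached from $(S_n,S'_n)$ by crossing only triangles in the closures of $f_n(\Hp_\delta)$ and $f_n'(\Hp_\delta)$ respectively. Let $o_n(\delta)$ be the least overlap of such a pair.

We choose $\eps\le1/4$, a small $\delta_0$ and a \emph{final time} as follows, using (E1) and (S1). The statements hold for all large $n$ and all pairs in $\mathscr P_n(\delta_0)$.
\begin{itemize}
\item In case (a), $\eps$ is arbitrary. The final time is the exit from $f(\Hp_R)$, with $R$ so large that either explorer visits $K_*$ afterwards with probability at most $\eps$.
\item In case (b), the final time is the exit from $U_0=\{11/2\le\re y\le3L/5,\ |\im y|\le4\}$. We take $\eps$ so small that, with probability at least $2\eps$, the first explorer completes a proper run before the final time.
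\end{itemize}
For small $\delta_0$, the paths leading to $\mathscr P_n(\delta_0)$ have no effect on $X$; in case (b) this uses (E3).

It suffices to find $c,w$ such that for each $\delta\le\delta_0$ there is $\delta'\le\delta$ with
\begin{equation}\label{eq:step}
o_n(\delta')\ge cp_nw+(1-cp_n)\,o_n(\delta)\qquad\text{for all large }n,
\end{equation}
since this can be iterated $J$ times. If there were no such $\delta'$, the bound would fail along a subsequence for pairs in $\mathscr P_n(\delta_n')$ with $\delta'_n\to0$. These pairs still converge to $(\fD,\fD')$, with interior tips in case (b). By \eqref{eq:concave}, it is enough to continue such a pair, within $\mathscr P_n(\delta)$, so that with probability at least $cp_n$ it arr at a pair of overlap at least $w$. We stop an explorer whenever it is about to leave its $\delta$-neighbourhood.

Take $M'=2e^{1/\eps^2}$. By transience, choose $M>M'$ so that $\sle$ in the complement of any hull contained in $\bar\Hp_2$, started from a boundary point in $\bar\Hp_2$, returns to $\Hp_{2M'}$ after leaving $\Hp_M$ with probability less than $\eps^2/2$. Take $\rho$ so small that $f(\Hp_{2M\rho})$ lies well inside both $\delta$-neighbourhoods. Let $z,r$ be given by Lemma \ref{lem:approach}. In case (b) we may assume that $r<1$ and, by (S2), that the two SLE laws up to the exit from $f(\Hp_{2\rho})$ are within $c_1$ in total variation.

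\begin{description}
\item[Approach] Run the explorers until they hit $\bar B(z,r/2)$, coupled so as to converge almost surely to two SLE curves which agree up to the exit from $f(\Hp_{2\rho})$ except with probability $c_1$. With probability at least $3c_1$, the two stopped curves are equal, they satisfy (i) of Lemma \ref{lem:approach}, and the conditional probability of (ii) exceeds $2c_1$ for both. Indeed, each of the last two requirements removes at most $2c_1$.

Work on this event. The lattice states converge to slit states $\fD_1$ and $\fD_1'$, which are equal in case (a) and agree in $U$ in case (b). By (E3), for large $n$ they are $rr_n$-ready after translation by a vertex nearest to $z$.

\item[Merging] By the definition of $p$, the next runs can be coupled so that, with probability at least $p_n$, both are proper around $z$ and have the same value of $X_{rr_n}$. Call the resulting pair \emph{successful}. Its two explorers have the same tip. The triangles they have crossed since the approach lie in $B(z,11r)\cup(z+rQ)$ and coincide outside $B(z,11r)$.

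\item[Entropy] Let $K\subset D_1$ be a compact set containing $z+r\bar Q$. Suppose that a successful pair has been continued by a common path in $K$, and is then run until it leaves a compact set $K'\subset K$. Let $\chi:D\to[0,1]$ be locally Lipschitz, equal to $0$ on $K'$ and to $1$ on $B(z,16r)$. In case (b), assume also that $K'\subset U_0$ and that $\chi=1$ outside a compact subset of an open set $U_1\Subset U$. We claim that, uniformly over all such pairs,
\begin{equation}\label{eq:ent}
\Ent(P|P')\le C\int_D|\nabla\chi|^2+o(1).
\end{equation}

For small $\zeta>0$, let $\Omega$ be the set of vertices in
\[
\{y\in D_1:\ \dist(y,\partial D_1)>\zeta,\ |y|<1/\zeta\}\setminus B(z,15r),
\]
intersected with $U_1$ in case (b). For large $n$ the two colourings agree on $\Omega$. On the parts of $\partial\Omega$ along $\partial B(z,15r)$ and $\partial U_1$ we have $\chi=1$. Let $y$ be any other vertex of $\partial\Omega$. Then $|h_t(y)-h'_t(y)|$ is at most its value at the end of the approach, plus the probabilities that a walk from $y$ reaches the unit-edge neighbourhood of $K\cup B(z,11r)$ before leaving each of the two domains at the end of the approach.

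Let $n\to\infty$ and then $\zeta\to0$. The two probabilities tend to $0$ by Beurling's estimate. The first term tends to $0$ by (E1); in case (b) we also use that the two limiting harmonic functions have the same boundary values in $U$. So, for any $\eta>0$ and a suitable $\zeta$, Lemma \ref{lem:entropy} applies to $\chi+\eta\chi'$, where $\chi'\ge0$ is a fixed Lipschitz function equal to $0$ on $K$ and to $1$ outside a compact subset of $D_1$. Lattice energies on $\Omega$ are asymptotically bounded by a constant times Dirichlet integrals. Letting $\eta\to0$ proves \eqref{eq:ent}.

\item[Escape] Consider the first explorer of any successful pair. We make three observations, valid for large $n$.

First, it enters $B(z,20r)$ with probability at most $1/4$. Its tip can be joined to $z+3Lr/4$, and from there to the target, without entering $B(z,Lr/3)$. So (E2) and the choice of $L$ apply.

Second, it returns to $f(\Hp_{M'\rho})$ after leaving $f(\Hp_{M\rho})$ with probability at most $\eps^2/2$. This follows from (E1) and the choice of $M$, because every sequence of successful states has a convergent subsequence.

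Third, for some compact $K\subset D_1$, the probability that it leaves $K$ before the final time and before entering $B(z,20r)$ is at most $\eps^2/2$. Again it suffices to check this along a sequence of successful states with a limit $\tilde\fD$. Let $Q'=z+r\{6\le\re y\le2L/3,\ |\im y|\le2\}$, a compact subset of $D_1$. Until it enters $B(z,20r)$, the path can leave $Q'$ only through $\partial Q'\setminus B(z,20r)$, which is a compact subset of $\tilde D$. From then until the final time it stays, with high probability, in a compact subset of $\tilde D\subset D_1$, by (E1) and (S1).

Let $E$ be the event that the explorer leaves $f(\Hp_{M\rho})$ while staying in $K\setminus B(z,20r)$, and that it then has conditional probability at least $1-\eps$ of staying in $K\setminus f(\Hp_{M'\rho})$ until the final time. By Markov's inequality, $E$ has probability at least $3/4-\eps^2/2-\eps\ge1/4$.

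Apply \eqref{eq:ent}, with $K'$ the part of $K\setminus B(z,20r)$ in the closure of $f(\Hp_{M\rho})$. Take for $\chi$ a radial cutoff between the radii $16r$ and $19r$ about $z$. In case (b), take its maximum with a fixed Lipschitz function $\chi_U$ which vanishes on $U_0$ and equals $1$ outside a compact subset of $U_1$. The Dirichlet integral is bounded independently of $\rho$, $M$ and $K$. By \eqref{eq:overlap}, the two explorers can be coupled to follow the same path, belonging to $E$, with probability at least a constant $c>0$ which does not depend on $\delta$.

\item[Conclusion] After these steps, which succeed with probability at least $cp_n$ for large $n$, use \eqref{eq:ent} once more. Now $K'$ is the part of $K\setminus f(\Hp_{M'\rho})$ inside the closure of $f(\Hp_R)$ in case (a), and inside $U_0$ in case (b). Let $\chi\circ f$ be $1$ on $\Hp_{2\rho}$, zero outside $\Hp_{M'\rho}$, and logarithmic in between. By conformal invariance its Dirichlet integral is $\pi\eps^2$.

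In case (a), Pinsker's inequality shows that the explorers can be kept equal until the final time except with probability $C\eps$. Hence their overlap is at least $1-C\eps$, and $\eps$ was arbitrary. In case (b), we take the maximum with $\chi_U$, so the entropy is bounded. With probability at least $2\eps-\eps$, the first explorer completes a proper run within $K'$. By \eqref{eq:overlap}, the overlap is at least some $w>0$ which does not depend on $\delta$.
\end{description}
This proves \eqref{eq:step}.
\end{proof}

\subsection{Proof of the coupling theorem}

\begin{proposition}\label{prop:doeblin}
We have $\inf_{r\ge r_0}p(r)>0$.
\end{proposition}

\begin{proof}
Suppose not. By \eqref{eq:crude}, there are $r_n\to\infty$ and $r_n$-ready states $S_n,S'_n$ such that
\begin{equation}\label{eq:contra}
O(S_n,S'_n)\le2p_n,\qquad p_n=\inf_{r_0\le r\le r_n}p(r)\to0,\qquad p_n>0 .
\end{equation}
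By readiness, Lemma \ref{lem:hit}(i) and Harnack's inequality, $Y(3r_n)$ is bounded below for both states. So, along a subsequence, both converge to continuum states containing $H$. We shall bring them to case (b) with positive probability.

\begin{description}
\item[Interior tips] Run the explorers independently until they reach $\{\re\ge r_n\}$ or leave $B(0,2r_n)$. With probability at least $c_1^2$, both do the former. Pass to a subsequence along which the paths in \eqref{eq:SS}, the capacities at these times and the indicator of this event converge jointly, and use Skorohod's theorem. On an event of positive probability, the stopped states then converge with interior tips on $\{\re y=1,\ |y|\le2\}$ to states $\fD_1,\fD_1'$ containing $H\cap\{\re>1\}$. Fix such an outcome.

\item[Merging of the limits] Let $V$ be the component containing $3$ of the intersection of $D_1$ with the rectangle $\{-3<\re y<7,\ |\im y|<3\}$. It is simply connected, and we consider $\sle$ in $V$ from the tip to $7$. Define $V'$ in the same way. The two domains agree in $\{\re>1\}$. By reversibility and (S2), the parts of the two curves after their last visit to $\{\re=2\}$ have equivalent laws. Given that part, each curve has positive probability of not having reached $\{\re=4\}$ earlier, by (S1). Hence the arcs between the first visits to $\{\re=4\}$ and to $\{\re=6\}$ have laws which are not mutually singular.

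By (S2), the law of $\sle$ in $V$ up to its first visit to $\{\re=6\}$ is absolutely continuous with respect to that of $\sle$ in $\fD_1$, and likewise for $V'$. So the curves in $\fD_1$ and $\fD_1'$ can be coupled so that, with positive probability, they stay in the rectangle until that time and coincide from their first visits to $\{\re=4\}$ onwards.

\item[Contradiction] Couple the explorers, stopped at $\{\re=6r_n\}$, to converge almost surely to these curves. With positive probability they have stayed in $B(0,10r_n)$ and the stopped states $\tilde S_n,\tilde S'_n$ are as in case (b). On this event, Lemma \ref{lem:amplify} gives $\liminf O(\tilde S_n,\tilde S'_n)/p_n\ge wcJ$ for every $J$. Applying \eqref{eq:concave} and Fatou's lemma to each of the two stages, we get $O(S_n,S'_n)/p_n\to\infty$. This contradicts \eqref{eq:contra}.\qedhere
\end{description}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:forget}]
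In case (a) of Lemma \ref{lem:amplify}, $p_n$ is a positive constant by Proposition \ref{prop:doeblin}. Letting $J\to\infty$ and $w\uparrow1$ gives $O(S_n,S'_n)\to1$.
\end{proof}

\section{Proof of the invariance principle}\label{sec:proof}

The proof has three parts. Lemma \ref{lem:ui} bounds a moment of order $p>1$ of the count in terms of first moments. Lemma \ref{lem:array} describes the states in which the explorer approaches small discs; it corresponds to the convergence of the normalized excursion law in \cite{MUB}. Together with Theorem \ref{thm:forget}, it identifies the first moments in Proposition \ref{prop:first}. A martingale argument then identifies the count itself.

\subsection{Uniform integrability}

For $s,R\ge1$ and an exponent $\alpha\in(1,3/2)$ to be fixed below, put
\[
u(s)=\sup\{\E_SN(B(0,s)):\ \crad_S(0)\ge40s\},\qquad
\bar u(R)=\sup_{1\le s\le R}s^{-\alpha}u(s).
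\]
Summing Lemma \ref{lem:hit}(iii) over a grid shows that $u(s)\ge cs^{3/2-\eps}$, so $\bar u(R)\to\infty$. Let $1\le s\le R$. If $B(y,2s)\subset D$, covering by boundedly many discs of radius $s/100$ gives $\E_SN(B(y,s))\le C\bar u(R)s^\alpha$. (For small $s$ this bound is trivial.) By Lemma \ref{lem:hit}(i) and the Markov property,
\begin{equation}\label{eq:whitney}
\E_SN(B(y,s))\le CY_S(y)\,\bar u(R)\,s^\alpha\qquad\text{if }d_S(y)\ge\max(5s,d_0).
\end{equation}

\begin{lemma}\label{lem:ui}
There are $p>1$ and $\alpha\in(1,3/2)$, with $\alpha p>3/2$, such that
\[
\|N(B(z,R))\|_p\le C\bar u(R)R^\alpha\qquad\text{whenever }R\ge1\text{ and }B(z,2R)\subset D .
\]
\end{lemma}

\begin{proof}
We may assume that $R$ is large. Let $y$ range over the centres of the triangles of $D_t$ in $B(z,3R/2)$, and put $s_t(y)=\max(1,\min(d_t(y),R)/5)$. The conditional expectation at time $t$ of the remaining count in $B(z,R)$ is at most
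\[
\Psi_t=C\bar u(R)\sum_yY_t(y)\,s_t(y)^{\alpha-2}.
\]
Indeed, a crossed triangle has a black and a white vertex. By the martingale property, the triangle centred at $y$ is thus crossed with probability at most $3Y_t(y)$, which handles those near $\partial D_t$. Any other triangle, at scale $s$, lies in at least $cs^2$ of the discs $B(y,s_t(y))$ of comparable size, and we use \eqref{eq:whitney}. By Garsia's lemma \cite[VI.99]{DM},
\[
\|N(B(z,R))\|_p\le p\,\|\sup_t\Psi_t\|_p\le C\bar u(R)\sum_s s^{\alpha-2}\|Z_s\|_p ,
\]
where $s\le R$ is dyadic and $Z_s=\sup_t\sum_yY_t(y)\mathbf 1\{s\le s_t(y)<2s\}$. With $\lambda=R/s$, we have $Z_s\le Cs^2\lambda^2$. We claim that
\begin{equation}\label{eq:Z}
\E Z_s\le Cs^2\lambda^{3/2-\beta/16}.
\end{equation}

We may assume that $\lambda$ is large. Put $\rho=\lambda^{1/2}s$ and $\rho'=\lambda^{1/4}s$. At any time, the points within distance $2\rho$ of the tip contribute at most $Cs^2\lambda$. Now fix $y$, and let $\tau$ be the first time at which the active triangle meets $\bar B(y,10s)$. The point $y$ contributes only after $\tau$, and $\p(\tau<\infty)\le C\lambda^{-1/2+\beta/16}$ by Lemma \ref{lem:hit}(ii).

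We follow a crosscut argument used for SLE in \cite{LR}. Let $V$ be the component of $y$ in $D_\tau\cap B(y,\rho')$; the tip at time $\tau$ is on its boundary. Let $\ell$ be the circular arc of $\partial V$ separating $y$ from $b$, and let $\sigma$ be the first time at which the active triangle meets $\ell$. If the tip reaches distance $2\rho$ from $y$ between $\tau$ and $\sigma$, the path makes an unforced crossing of the annulus of radii $\rho'$ and $\rho$. By (E2), this has conditional probability at most $C\lambda^{-\beta/4}$.

At time $\sigma$, the tip can be joined to $b$ outside $V\cap B(y,\rho'-2)$. Hence, if $y\in D_\sigma$, its component in $D_\sigma\cap B(y,\rho'-2)$ touches vertices of only one colour, and $Y_\sigma(y)\le C\lambda^{-\beta/4}$ by Beurling's estimate. The maximal inequality for supermartingales bounds the conditional mean of $\sup_{t\ge\sigma}Y_t(y)$ by $2Y_\sigma(y)^{1/2}\le C\lambda^{-\beta/8}$. Summing over the $O(s^2\lambda^2)$ points $y$ proves \eqref{eq:Z}.

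Interpolating with the deterministic bound gives $\|Z_s\|_p\le Cs^2\lambda^{3/2-\beta/32}$ for some $p>1$. Choose $\alpha<3/2$ larger than both $3/2-\beta/32$ and $3/(2p)$, and sum over $s$.
\end{proof}

\subsection{The normalization and the first moment}

Let $\mathscr S$ be the space of continuum states containing $0$. Such a state is described by its normalized conformal map from the unit disc and two points of the unit circle, and we use the corresponding locally uniform topology. Let $\mathscr S_{40}$ consist of the states with $\crad(0)=40$.

For a vertex $x$, let $T=T(x,s)$ be the first time at which $x$ lies in the current domain and $\crad(x)<40s$. Let $\Sigma(x,s)\in\mathscr S$ be the state at that time, translated by $-x$ and divided by $s$. A single step changes the conformal radius by a factor $1+o(1)$ as $s\to\infty$, by Beurling's estimate. No triangle centred in $B(x,s)$ is crossed before $T$. Given $S_n\to\fD$ at scale $r_n$, a non-negative $\phi\in C_c(D)$ and numbers $\lambda_n$, put $s_n=r_n/\lambda_n$ and
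\[
\nu_n(\cdot)=\lambda_n^{1/2}r_n^{-2}\sum_x\phi(x/r_n)\,
\E_{S_n}\bigl[Y_T(x);\ T(x,s_n)<\infty,\ \Sigma(x,s_n)\in\cdot\,\bigr].
\]

\begin{lemma}\label{lem:array}
There is a universal finite measure $\nu$, with support $\mathscr S_{40}$, such that $\nu_n\to\E\,\Theta(\phi)\,\nu$ weakly, for all such $\phi$, whenever $\lambda_n\to\infty$ slowly enough.
\end{lemma}

Here ``slowly enough'' means that $\lambda_n\le\bar\lambda_n$, for a sequence $\bar\lambda_n\to\infty$ which depends only on the states and their scales.

\begin{proof}
If $\lambda_n\to\lambda$, a large finite number, (E1) shows that $\nu_n$ converges to the analogous measure for $\sle$, with $Y=\min(\theta,\pi-\theta)/\pi$ and the sum replaced by an integral. By a diagonal argument, it suffices to let $\lambda\to\infty$ in that measure. By (S4), it is a universal constant times
\[
\int\phi(y)\,G(y)\,\E^*_y\Bigl[\frac{Y_T(y)}{\sin\theta_T(y)};\ \Sigma(y,1/\lambda)\in\cdot\,\Bigr]dy,
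\]
where $\E_y^*$ refers to radial $\sle(2)$ towards $y$. The weight is bounded, positive and continuous.

By Koebe's theorem, $\Sigma(y,1/\lambda)$ is determined by the driving pair during the last $t$ units of radial time, up to an error which tends to $0$ uniformly as $t\to\infty$. Its law therefore converges, by (S4), to a limit which does not depend on $y$ or $\fD$. Dominated convergence and (S3) give the stated limit.

It remains to find the support. Every state is a limit of smooth Jordan states $(D,a,b)$. In turn, such a state is approximated by a huge disc slit along the following simple curve: come from the circle to $b$, go almost once around $\partial D$, and turn back just inside $D$ as far as $a$. The stationary driving pair has a starting point of full support and is driven by a Brownian motion. So it stays close to the driving pair of this slit with positive probability.
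\end{proof}

Call a scale $s$ \emph{good} if $u(s)\ge\bar u(s)s^\alpha/2$. Write $N^r(\phi)=\int\phi(y/r)\,N(dy)$.

\begin{lemma}\label{lem:compare}
Let $s_n\to\infty$ be good scales. Along a subsequence, there is $\kappa\in(0,\infty)$ with the following property. If $S_n\to\fD$ at scale $r_n=\lambda_ns_n$, where $\lambda_n\to\infty$ and the conclusion of Lemma \ref{lem:array} holds, then for $\phi\in C_c(D)$,
\[
\E_{S_n}N^{r_n}(\phi)=\bigl(\kappa\,\E\,\Theta(\phi)+o(1)\bigr)\,\lambda_n^{3/2}\,u(s_n).
\]
\end{lemma}

\begin{proof}
For states with $\crad_S(0)\ge39s_n$, put
\[
\Phi_n(S)=\frac{\E_SN(B(0,s_n))}{u(s_n)\,Y_S(0)},
\]
with $0/0=0$. By \eqref{eq:whitney} and goodness, $\Phi_n\le C$. By Theorem \ref{thm:forget} and Lemma \ref{lem:ui}, $\Phi_n(S_n')-\Phi_n(S''_n)\to0$ whenever $S'_n$ and $S''_n$ converge at scale $s_n$ to the same element of $\mathscr S_{40}$. This also holds along any subsequence, so the functions $\Phi_n$ are asymptotically equicontinuous. Hence, along a subsequence, there is a bounded continuous $\Phi\ge0$ on $\mathscr S_{40}$ such that $\Phi_n(S'_n)\to\Phi(\fD')$ whenever $S'_n\to\fD'\in\mathscr S_{40}$.

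The function $\Phi$ is not identically zero. By the definition of $u$ and the Markov property at $T(0,s_n)$, there are states with $\crad(0)\sim40s_n$ and $\E N(B(0,s_n))\ge u(s_n)/2$. They satisfy $\Phi_n\ge1$ and, since $\Phi_n\le C$, also $Y(0)\ge c$. So they have a limit point in $\mathscr S_{40}$ at which $\Phi\ge1$. As $\nu$ has full support, $\nu(\Phi)>0$.

For $\phi\ge0$, the Markov property at the times $T(x,s_n)$ gives
\[
\sum_x\phi(x/r_n)\,\E_{S_n}N(B(x,s_n))=r_n^2\lambda_n^{-1/2}u(s_n)\,\nu_n(\Phi_n),
\]
and $\nu_n(\Phi_n)\to\E\,\Theta(\phi)\,\nu(\Phi)$. Every centre of a triangle lies in $(c_2+o(1))s_n^2$ of the discs $B(x,s_n)$, where $c_2>0$ is a lattice constant. By uniform continuity of $\phi$, the left-hand side is therefore $c_2s_n^2[\E N^{r_n}(\phi)+o(1)\E N^{r_n}(\phi_1)]$, where $\phi_1\in C_c(D)$ is non-negative and equals $1$ near the support of $\phi$. The same identity, for a function larger than $\phi_1$, bounds the error term. The lemma follows with $\kappa=\nu(\Phi)/c_2$.
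\end{proof}

\begin{proposition}\label{prop:first}
If $S_n\to\fD$ at scale $r_n$ and $\phi\in C_c(D)$, then $\E_{S_n}N^{r_n}(\phi)/m(r_n)\to\E\,\Theta(\phi)$. The function $m$ is regularly varying of index $3/2$, and $\bar u(r)r^\alpha\le Cm(r)$ for large $r$.
\end{proposition}

\begin{proof}
We first show that there is $\Lambda$ such that $\bar u(\Lambda R)>2\bar u(R)$ for all large $R$. Otherwise there are $R_n\to\infty$ with $\bar u(nR_n)\le2\bar u(R_n)$. Choose $s_n\le R_n$ with $s_n^{-\alpha}u(s_n)\ge\bar u(R_n)/2$. These scales are good and tend to infinity, and $u(\lambda s_n)\le4\lambda^\alpha u(s_n)$ for $1\le\lambda\le n$. On the other hand, apply Lemma \ref{lem:compare} to the states $S^{50r_n}$, where $r_n=\lambda_ns_n$ and $\lambda_n\to\infty$ slowly. This gives $u(\lambda_ns_n)\ge c\lambda_n^{3/2}u(s_n)$ along a subsequence, which is impossible since $\alpha<3/2$.

Consequently, for every large $r$ there is a good scale $s\in(r/\Lambda,r]$ with $s^{-\alpha}u(s)\ge\bar u(r)/2$.

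Now let $S_n\to\fD$ at scale $r_n$. We can choose good scales $s_n$ with $r_n/s_n\to\infty$ so slowly that Lemma \ref{lem:array} applies both to $S_n$ and to $S^{r_n}$. Every subsequence has a further one along which Lemma \ref{lem:compare} holds, with the same $\kappa$ for both sequences. Taking the quotient and using \eqref{eq:m} proves the first assertion. (Indicators of discs are approximated from above and below by continuous functions.) Applied to $S^{\lambda r}$ at scale $r$, it gives $m(\lambda r)/m(r)\to\lambda^{3/2}$.

Finally, apply the first assertion to the almost extremal states in the proof of Lemma \ref{lem:compare}. It gives $u(s)\le Cm(s)$ for all large good $s$. The second paragraph and regular variation then give $\bar u(r)r^\alpha\le Cm(r)$.
\end{proof}

\subsection{Identification of the limit}

As in \cite{LS,LV}, we use the uniqueness of the Doob--Meyer decomposition.

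\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mu_n$ be the measure $N_n/m(r_n)$, scaled in space by $1/r_n$. By Lemma \ref{lem:ui} and Proposition \ref{prop:first}, its mass on any compact subset of $D$ is bounded in $L^p$ for large $n$. Let $(\gamma,\mu)$ be a subsequential limit in law of $(\gamma_n,\mu_n)$, in the sense of \eqref{eq:SS} and of vague convergence in $D$. We may assume that the convergence is almost sure. It suffices to prove that $\mu=\Theta$. The limit is then a function of $\gamma$, which gives convergence in probability in any coupling as in the statement, and the $L^p$ bound gives convergence in $L^1$.

\begin{description}
\item[Continuity] Cover a compact set by $O(\delta^{-2})$ discs $B_i$ of radius $\delta$. Apply Lemma \ref{lem:ui} when the explorer first comes within $3\delta$ of the centre of $B_i$, and use Lemma \ref{lem:hit}(ii). We get
\[
\limsup_n\sum_i\E\,\mu_n(B_i)^p\le C\delta^{-2+1/2-\eps+\alpha p},
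\]
which tends to $0$ with $\delta$ for small $\eps$. So $\mu$ has no atoms, and it is clearly carried by $\gamma$.

Fix a non-negative $\phi\in C_c(D)$, and let $A_t$ be the integral of $\phi$ over $\gamma[0,t]$ with respect to $\mu$. Since $\gamma$ is simple, $A$ is continuous. The past and the future at time $t$ share only a point of zero mass, so the corresponding processes $A^n$ for $\mu_n$ converge to $A$. Define $\Theta_t$ in the same way from $\Theta$.

\item[Conditional means] Fix $t$, and stop the explorer at the first step at which its capacity exceeds $t$. The stopped states converge to the slit state $\fD_t$. Let $\Xi$ be a bounded continuous functional of $(\gamma,A)$ on $[0,t]$. By the Markov property of the explorer and (E1), the future of $\gamma$ given $(\gamma,A)$ on $[0,t]$ is an $\sle$ in $\fD_t$. Thus
\[
\E[\Xi\,(\Theta_\infty-\Theta_t)]=\E\bigl[\Xi\;\E_{\fD_t}\Theta(\phi)\bigr].
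\]
Next, multiply $\phi$ by a continuous function of the distance to the past, which vanishes below $\delta$ and increases to $1$ as $\delta\downarrow0$. For the resulting test function $\phi_\delta$, the Markov property, Proposition \ref{prop:first} for the stopped states and uniform integrability give $\E[\Xi\,\mu(\phi_\delta)]=\E[\Xi\,\E_{\fD_t}\Theta(\phi_\delta)]$. Letting $\delta\downarrow0$,
\[
\E[\Xi\,(A_\infty-A_t)]=\E\bigl[\Xi\;\E_{\fD_t}\Theta(\phi)\bigr].
\]
\end{description}
Hence $A_t-\Theta_t$ is a martingale for the filtration of $(\gamma,A)$. It is continuous, has finite variation and starts at $0$, so it vanishes. Therefore $\mu(\phi)=\Theta(\phi)$ for every $\phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:natural}]
By Rad\'o's theorem \cite{Pom}, the maps $f_n$ can be chosen to converge uniformly. So we may assume that $\gamma_n\to\gamma$ uniformly in the capacity parametrization.

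The triangles at distance between $s$ and $2s$ from $\partial D_n$ are covered by $O(n/s)$ discs of radius $s/4$, to which Lemma \ref{lem:ui} applies. There are $O(n)$ triangles at bounded distance from $\partial D_n$. Hence the number of steps within distance $\delta n$ of $\partial D_n$ has $L^p$ norm at most
\[
Cn+C\sum_{s\le\delta n,\ s\text{ dyadic}}\frac ns\,\bar u(n)s^\alpha\le\bigl(o(1)+C\delta^{\alpha-1}\bigr)\,m(n).
\]
With Theorem \ref{thm:main}, this shows that $\mu_n\to\Theta$ weakly on the plane, in probability, and that the total masses converge in $L^1$. As in the previous proof, the normalized number of steps up to capacity $t$ converges to $\Theta(\gamma[0,t])$. The limit is continuous and strictly increasing on $[0,\infty]$, so the convergence is uniform and the inverse clocks converge as well. Composing them with $\gamma_n$ finishes the proof.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

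We obtained the natural parametrization of the harmonic explorer from three inputs: convergence of the path in arbitrary domains, a bound on unforced crossings, and estimates for its discrete harmonic function, of which the main one is Lemma \ref{lem:entropy}. As in \cite{MUB}, the price of avoiding local estimates is that the normalization is implicit. This leaves two questions.

\begin{openproblem}
Show that $m(r)\sim cr^{3/2}$ for some constant $c>0$. We have only proved regular variation. A pure power should follow from polynomial rates in Theorem \ref{thm:forget} and in Lemma \ref{lem:array}.
\end{openproblem}

\begin{openproblem}
Prove a pointwise form of Proposition \ref{prop:first}: the probability of crossing a given triangle near $r_ny$, multiplied by $r_n^2/m(r_n)$, should converge to a constant multiple of $G(y)$. This seems to require a version of Theorem \ref{thm:forget} for the explorer conditioned to cross that triangle.
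\end{openproblem}

\end{document}
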